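\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue},urlcolor={purple}]{hyperref}

\let\le\leqslant
\let\ge\geqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Dom}{\mathsf D}
\newcommand{\calL}{\mathscr L}
\newcommand{\M}{\mathcal M}
\newcommand{\FM}{\mathfrak F}
\newcommand{\me}{m_{\rm e}}
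\newcommand{\mo}{m_{\rm o}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rad}{Rad}
\allowdisplaybreaks

\title[Maximal regularity in arbitrary Banach spaces]
{A martingale characterisation of maximal regularity in arbitrary Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise maximal $L^p$-regularity, for every $p\in[1,\infty)$, without any assumption on the underlying Banach space. If $-A$ generates a bounded analytic semigroup $S$, then $A$ has maximal $L^p$-regularity if and only if the operators $S(t)$ and $tAS(t)$ define bounded martingale transforms along decreasing sequences of times. Equivalently, the dyadic samples of the symbol $A(i\xi+A)^{-1}$ are uniformly bounded Haar multipliers. For UMD spaces this is Weis's theorem. In general it identifies exactly what has to be added to $R$-sectoriality.

Several facts known for UMD spaces thereby extend to all Banach spaces. The equations $u'+Au=f$ and $-u''+A^2u=f$ have maximal regularity simultaneously. Maximal regularity passes to products of commuting semigroups, and to all rotations and fractional powers permitted by the angle of $R$-sectoriality. Finally, we determine the Schauder decompositions whose lacunary diagonal multiplier has maximal regularity.
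\end{abstract}

\maketitle

\section{Introduction}

Let $-A$ generate a bounded analytic semigroup $(S(t))_{t\ge0}$ on a Banach space $X$. The operator $A$ has maximal $L^p$-regularity if the solution of
\[
        u'(t)+Au(t)=f(t),\qquad u(0)=0,
\]
satisfies
\[
        \|Au\|_{L^p(\R_+;X)}\le C\|f\|_{L^p(\R_+;X)}.
\]
This estimate is the usual starting point for solving quasilinear parabolic equations by linearisation, and it is a basic problem to decide which operators satisfy it; see \cite[Chapters 17 and 18]{HNVW3}.

For UMD spaces and $1<p<\infty$ the answer is given by Weis's theorem \cite{Weis}: maximal $L^p$-regularity holds if and only if the set $\{S(t),\,tAS(t):t>0\}$ is $R$-bounded, that is, $A$ is $R$-sectorial of angle less than $\frac\pi2$. This condition remains necessary in every Banach space \cite{CP}. Lorist, van Neerven, Veraar and Weis \cite{LNVW} recently proved that it is not sufficient. Their example is a diagonal operator on $\ell^1(\ell^r)$, $r>1$, which even has a bounded $H^\infty$-calculus of angle zero. Outside the UMD class there are sufficient conditions, notably those of Da Prato--Grisvard \cite{DPG} and Kalton--Kucherenko \cite{KK}, and the endpoints $p=1,\infty$ were characterised by Kalton--Portal \cite{KP}. For $1<p<\infty$ we know of no earlier characterisation that is valid in all Banach spaces.

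We give such a characterisation here. $R$-boundedness tests a family of operators on sums of independent symmetric random variables. We replace these by martingale differences $d_1,\dots,d_N$ and, at the same time, prescribe the order in which the operators are applied. For every Banach space $X$ and every $p\in[1,\infty)$ we prove that the following assertions are equivalent; see Theorem \ref{thm:main}.
\begin{enumerate}[label={\rm(\roman*)}, leftmargin=*]
\item $A$ has maximal $L^p$-regularity.
\item\label{it:intro2} For all martingale difference sequences and all $t_1\ge\dots\ge t_N>0$,
\[
 \Big\|\sum_{n=1}^N S(t_n)d_n\Big\|_p+\Big\|\sum_{n=1}^N t_nAS(t_n)d_n\Big\|_p
 \le C\Big\|\sum_{n=1}^N d_n\Big\|_p .
\]
\item\label{it:intro3} $A$ is $R$-sectorial of angle less than $\frac\pi2$, and for all martingale difference sequences and all $0<\lambda_1\le\dots\le\lambda_N$,
\[
 \Big\|\sum_{n=1}^N A(\lambda_n+A)^{-1}d_n\Big\|_p\le C\Big\|\sum_{n=1}^N d_n\Big\|_p .
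\]
\item\label{it:intro4} The Haar multipliers with coefficients $(A(i2^n\xi+A)^{-1})_{n\ge1}$ are bounded on $L^p(0,1;X)$, uniformly in $\xi\in\R\setminus\{0\}$.
\end{enumerate}
The ordering is essential. For invertible $A$, the inequality in \ref{it:intro3} without this restriction would force $X$ to be UMD. If $X$ is UMD and $p>1$, then \ref{it:intro2} is the same as $R$-boundedness, and we recover Weis's theorem.

\medskip

The characterisation allows one to carry over to arbitrary Banach spaces arguments that so far depended on $R$-boundedness. Cl\'ement and Guerre-Delabri\`ere \cite{CG} showed that maximal regularity of first-order problems implies that of second-order boundary value problems, and they obtained the converse for UMD spaces. For the problem on the real line we prove, in every Banach space, that
\[
\begin{gathered}
u'+Au=f\text{ has maximal $L^p$-regularity}\\
\Longleftrightarrow\\
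-u''+A^2u=f\text{ has maximal $L^p$-regularity}.
\end{gathered}
\]
An operator that is $R$-sectorial of angle less than $\frac\pi2$ has maximal regularity as soon as one of its fractional powers $A^\alpha$, $0<\alpha<1$, has it; see Corollary \ref{cor:powers}. Maximal regularity is also preserved by products of commuting semigroups; see Corollary \ref{cor:sums}. Finally, for any Schauder decomposition $(P_k)_{k\ge1}$ of any Banach space,
\[
\begin{gathered}
\sum_{k\ge1}2^kP_k\text{ has maximal $L^p$-regularity}\\
\Longleftrightarrow\\
\sum_{k=1}^NP_k\,\E(\,\cdot\,|\mathscr F_k)\text{ is bounded on $L^p(\Omega;X)$, uniformly over all filtrations};
\end{gathered}
\]
see Corollary \ref{cor:Schauder}. The deterministic counterexamples of \cite{LNVW} are instances in which the second property fails.

\medskip

Our theorem is a version, for a single operator, of the Burkholder--Bourgain theorem \cite{Bur,Bou} relating martingale transforms to the Hilbert transform. Work in that tradition describes properties of the space; see \cite{GMS} for even multipliers, \cite{GW} for operator-valued martingale transforms in UMD spaces, and \cite{LvN,vN} for recent developments. Bourgain's passage from Fourier multipliers to martingales places the steps of the martingale at ever more widely separated frequencies. This is not available here, since the frequencies are tied to the spectrum of $A$. Instead we feed the Cauchy problem with the paths of a stationary Markov chain whose generator has the differences $d_n$ as eigenfunctions. This is a transference argument in the spirit of \cite{CW}; semigroups built from a filtration were used for a different purpose in \cite{MTX}.

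For the converse we average dyadic operators over translated and dilated grids, following Petermichl \cite{Pet}, and solve a functional equation with a dominant term, as Vagharshakyan \cite{Vag} does for scalar kernels. The difficulty is that dyadic shifts need not be bounded on $L^p(0,1;X)$. We obtain the operator-weighted shifts that we need by changing the order in which the binary digits of a point are revealed, and by multiplying the resulting transforms with a randomisation argument of Kalton--Weis type \cite{KaWe}. This controls the odd part of the symbol $A(i\xi+A)^{-1}$. The even part is then recovered from a differential identity.

Section \ref{sec:prelim} collects the standard facts that we use. The characterisation is stated and proved in Section \ref{sec:main}, and its consequences are derived in Section \ref{sec:cons}. Stochastic maximal regularity, the other subject of \cite{LNVW}, is not treated here.

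\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a complex Banach space and $p\in[1,\infty)$. We write $\|\cdot\|_p$ for the norm of an $X$-valued $L^p$-space, and we let operators on $X$ act pointwise on such spaces. Rademacher variables $\varepsilon_k$ are real-valued, and $R$-bounds are computed with $p$-th moments. Other conventions change only the constants; see \cite[Chapters 6 and 8]{HNVW2}.

\subsection{Sectorial operators}
Sectorial operators are densely defined, but need not be injective. Their angles of sectoriality and $R$-sectoriality are denoted by $\omega(A)$ and $\omega_R(A)$. For $0<\sigma<\pi$ let $\Sigma_\sigma=\{z\ne0:|\arg z|<\sigma\}$, and let $H^1(\Sigma_\sigma)$ be the Banach space of holomorphic functions on $\Sigma_\sigma$ with
\[
 \|\psi\|_{H^1}:=\sup_{|\nu|<\sigma}\int_0^\infty|\psi(e^{i\nu}t)|\frac{\dd t}{t}<\infty .
\]
Dilations act isometrically on this space. By Cauchy's formula, on every smaller sector $\psi$ is bounded and $z\psi'(z)$ belongs to $H^1$. Put
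\[
 \rho(z):=\frac{z}{1+z},\qquad \mathcal E(\Sigma_\sigma):=H^1(\Sigma_\sigma)+\C\rho+\C\1 .
\]
If $\omega(A)<\nu<\sigma$, then the Dunford integral
\[
 \psi(A)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\psi(z)R(z,A)\dd z,\qquad \psi\in H^1(\Sigma_\sigma),
\]
together with $\rho(A)=A(1+A)^{-1}$, defines the usual multiplicative calculus on $\mathcal E(\Sigma_\sigma)$. For this calculus, for fractional powers and for the composition rule we refer to \cite[Chapters 2 and 3]{Haase} and \cite[Chapter 10]{HNVW2}. The following standard facts hold in every Banach space.
\begin{enumerate}[label={\rm(R\arabic*)}, leftmargin=*]
\item\label{R1} If $\{A(\lambda+A)^{-1}:\lambda>0\}$ is $R$-bounded, then $A$ is $R$-sectorial.
\item\label{R2} If $\omega_R(A)<\nu<\sigma$, then the set of all $\psi(A)$ with $\psi\in H^1(\Sigma_\sigma)$ and $\int_{\partial\Sigma_\nu}|\psi(z)|\frac{|{\rm d}z|}{|z|}\le1$ is $R$-bounded.
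\item\label{R3} If $A$ is $R$-sectorial and $0<\alpha\le1$, then $\omega_R(A^\alpha)\le\alpha\,\omega_R(A)$.
\item\label{R4} If $-A$ generates a bounded analytic semigroup $S$, then $\omega_R(A)<\frac\pi2$ if and only if $\{A(i\xi+A)^{-1}:\xi\in\R\setminus\{0\}\}$ is $R$-bounded, if and only if $\{S(t),\,tAS(t):t>0\}$ is $R$-bounded.
\end{enumerate}
Fact \ref{R1} is a Neumann series argument, and \ref{R2} holds because $R$-boundedness passes to closed absolutely convex hulls. Fact \ref{R3} follows by applying \ref{R2} to the dilates of $(1+e^{i\theta}z^\alpha)^{-1}-(1+z)^{-1}$. For \ref{R4} see \cite[Theorem 2.20]{KuWe}.

\subsection{Maximal regularity and Fourier multipliers}
Let $-A$ generate a bounded analytic semigroup $S$, and put $u_f(t)=\int_0^tS(t-s)f(s)\dd s$. We say that $A$ has \emph{maximal $L^p$-regularity} if, for all $f\in L^p(\R_+;X)$, the function $u_f$ takes values in $\Dom(A)$ almost everywhere and $\|Au_f\|_p\le C\|f\|_p$. The corresponding property on a bounded interval reduces to this one on replacing $A$ by $w+A$ with $w$ large; see \cite[Section 17.2]{HNVW3}.

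We say that \emph{$-u''+A^2u=f$ has maximal $L^p$-regularity} if
\begin{equation}\label{eq:second}
 \|\mathcal Kf\|_{L^p(\R;X)}\le C\|f\|_{L^p(\R;X)},\qquad
 \mathcal Kf(t):=\frac12\int_\R AS(|t-s|)f(s)\dd s,
\end{equation}
for all compactly supported $f\in L^p(\R;\Dom(A))$. If $A$ is invertible, then $\mathcal Kf=A^2u$, where $u$ is the decaying solution of the equation on $\R$.

We use the Fourier transform $\widehat f(\xi)=\int_\R e^{-i\xi t}f(t)\dd t$. For a bounded continuous function $a:\R\setminus\{0\}\to\calL(X)$, let $\|a\|_{\FM_p}\in[0,\infty]$ be the least constant such that
\[
 \|\mathscr F^{-1}(ag)\|_p\le\|a\|_{\FM_p}\|\mathscr F^{-1}g\|_p
\]
for all $g\in L^1(\R;X)$ with $\mathscr F^{-1}g\in L^p(\R;X)$. This norm is submultiplicative and dilation invariant, and it obeys Minkowski's integral inequality. By dominated convergence and Fatou's lemma, it is lower semicontinuous under bounded pointwise convergence.

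The symbol of the Cauchy problem and its even and odd parts are
\[
 m(\xi):=A(i\xi+A)^{-1},\qquad \me(\xi):=A^2(\xi^2+A^2)^{-1},\qquad \mo(\xi):=-i\xi A(\xi^2+A^2)^{-1}.
\]
Differentiation gives the identities
\begin{equation}\label{eq:ODE}
 \xi m'(\xi)=m(\xi)^2-m(\xi),\qquad \xi\me'(\xi)=2\mo(\xi)^2 .
\end{equation}

\begin{lemma}\label{lem:mult}
If $\|m\|_{\FM_p}<\infty$, then $A$ has maximal $L^p$-regularity.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(\R_+)\otimes\Dom(A)$ and $\delta,t>0$,
\[
 \int_0^te^{-\delta(t-s)}AS(t-s)f(s)\dd s=\frac1{2\pi}\int_\R e^{i\xi t}A(\delta+i\xi+A)^{-1}\widehat f(\xi)\dd\xi .
\]
Letting $\delta\downarrow0$ we find $Au_f=\mathscr F^{-1}(m\widehat f)$ on $\R_+$. The result follows by density and the closedness of $A$.
\end{proof}

\section{Maximal regularity and ordered martingale multipliers}\label{sec:main}

In this section we state and prove the characterisation. The passage from maximal regularity to martingale transforms is carried out in Subsection \ref{ss:transference}. Subsection \ref{ss:calculus} shows that one may then replace the resolvent by other functions of $A$. The way back occupies Subsections \ref{ss:shifts} and \ref{ss:averaging}.

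\subsection{Definition and main result}
By a \emph{martingale difference sequence} we mean a sequence
\[
 d_n=(\E_n-\E_{n-1})f,\qquad n=1,\dots,N,
\]
where $f$ is an $X$-valued function on a finite probability space $(\Omega,\P)$ and $\E_n$ are the conditional expectations of a filtration $\mathscr F_0\subseteq\dots\subseteq\mathscr F_N$. Note that $\|\sum_nd_n\|_p\le2\|f\|_p$.

\begin{definition}
A function $M:(0,\infty)\to\calL(X)$ is an \emph{ordered martingale multiplier} on $L^p$, notation $M\in\M_p$, if there is a constant $C$ such that
\[
 \Big\|\sum_{n=1}^NM(\lambda_n)d_n\Big\|_p\le C\Big\|\sum_{n=1}^Nd_n\Big\|_p
\]
for all $N\ge1$, all martingale difference sequences $(d_n)_{n=1}^N$ and all $0<\lambda_1\le\dots\le\lambda_N$. The least such constant is denoted by $\|M\|_{\M_p}$. A sectorial operator $A$ is called \emph{$\M_p$-sectorial} if $\lambda\mapsto A(\lambda+A)^{-1}$ belongs to $\M_p$.
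\end{definition}

\begin{lemma}\label{lem:basic}
The following assertions hold.
\begin{enumerate}[label={\rm(\arabic*)}, leftmargin=*]
\item $\M_p$ is an algebra under pointwise multiplication and contains the constants.
\item If $\tau:(0,\infty)\to(0,\infty)$ is non-decreasing, then $\|M\circ\tau\|_{\M_p}\le\|M\|_{\M_p}$.
\item Every $M\in\M_p$ has $R$-bounded range. In particular, $\M_p$-sectorial operators are $R$-sectorial.
\item If $X$ is UMD and $p>1$, then every $M$ with $R$-bounded range belongs to $\M_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) holds because $(M(\lambda_n)d_n)_{n=1}^N$ is again a martingale difference sequence, and (2) is clear. For (3), arrange the given $\lambda_n$ in increasing order, take $d_n=\varepsilon_nx_n$, and use \ref{R1}. Assertion (4) is well known (cf.\ \cite{GW}): insert random signs by the UMD property, apply $R$-boundedness pointwise, and remove the signs again.
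\end{proof}

Let $E_n$ denote the conditional expectation on $[0,1)$ with respect to the dyadic intervals of length $2^{-n}$.

\begin{theorem}\label{thm:main}
Let $X$ be a Banach space, let $p\in[1,\infty)$, and let $-A$ generate a bounded analytic semigroup $S$ on $X$. The following assertions are equivalent:
\begin{enumerate}[label={\rm(\arabic*)}, leftmargin=*]
\item\label{it:MR} $A$ has maximal $L^p$-regularity;
\item\label{it:second} the equation $-u''+A^2u=f$ has maximal $L^p$-regularity;
\item\label{it:Msect} $A$ is $\M_p$-sectorial and $\omega_R(A)<\frac\pi2$;
\item\label{it:semigroup} the functions $\lambda\mapsto S(1/\lambda)$ and $\lambda\mapsto\lambda^{-1}AS(1/\lambda)$ belong to $\M_p$;
\item\label{it:Haar} there is a constant $K$ such that, for all $N\ge1$ and $\xi\in\R\setminus\{0\}$,
\begin{equation}\label{eq:Haar}
 \Big\|\sum_{n=1}^NA(i2^n\xi+A)^{-1}(E_n-E_{n-1})\Big\|_{\calL(L^p(0,1;X))}\le K .
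\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
By Lemma \ref{lem:basic}, the equivalence of \ref{it:MR} and \ref{it:semigroup} contains Weis's theorem. If $A$ is invertible, then $A(\lambda+A)^{-1}$ tends strongly to $I$ as $\lambda\downarrow0$ and to $0$ as $\lambda\to\infty$. Hence, if the $\lambda_n$ could be taken in arbitrary order, all martingale transforms with coefficients in $\{0,1\}$ would be uniformly bounded, and $X$ would be UMD.
\end{remark}

\subsection{Transference to Markov chains}\label{ss:transference}
We begin with the necessity of the martingale inequality. Only the even part of the kernel is needed, and this is what yields the result on second-order equations.

\begin{proposition}\label{prop:transference}
Let $-A$ generate a bounded analytic semigroup and suppose that \eqref{eq:second} holds with constant $C$. Then $\|\lambda\mapsto A(\lambda+A)^{-1}\|_{\M_p}\le C$ and $\omega_R(A)<\frac\pi2$.
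\end{proposition}

\begin{proof}
For $x\in\Dom(A)$ and $\lambda\ne0$ with $\operatorname{Re}\lambda\ge0$, put
\[
 V_t(\lambda)x:=\int_0^te^{-\lambda s}AS(s)x\dd s=A(\lambda+A)^{-1}x-e^{-\lambda t}(\lambda+A)^{-1}AS(t)x .
\]
Since $\|AS(t)\|\lesssim 1/t$, we have
\begin{equation}\label{eq:Vt}
 \lim_{t\to\infty}V_t(\lambda)x=A(\lambda+A)^{-1}x .
\end{equation}

\smallskip
\emph{Step 1: The martingale inequality.}
Let $(d_n)_{n=1}^N$ be a martingale difference sequence on $(\Omega,\P)$ and put $f=\sum_nd_n$. We may assume that every point of $\Omega$ has positive probability and, by density, that the $d_n$ take values in $\Dom(A)$. Given $0=\lambda_0<\lambda_1\le\dots\le\lambda_N$, define
\[
 \mathcal D:=\sum_{n=1}^N(\lambda_n-\lambda_{n-1})(I-\E_{n-1}).
\]
As $(I-\E_{n-1})d_j$ equals $d_j$ for $n\le j$ and $0$ otherwise, we have $\mathcal Dd_j=\lambda_jd_j$.

Each $\E_{n-1}$ is a stochastic matrix that is self-adjoint on $L^2(\Omega)$. Thus $-\mathcal D$ generates a Markov chain $(Z_t)_{t\ge0}$ on $\Omega$ which, started from $\P$, is stationary and reversible. Denoting the expectation for this chain by $\widetilde\E$, we therefore have
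\[
 \widetilde\E\big(d_n(Z_s)\,\big|\,Z_t\big)=e^{-\lambda_n|t-s|}d_n(Z_t),\qquad s,t\ge0 .
\]

Fix $T>0$ and let $F(s):=\1_{(0,T)}(s)f(Z_s)$. Almost every path of $F$ is a $\Dom(A)$-valued step function. For $0<t<T$,
\[
 \widetilde\E\big(\mathcal KF(t)\,\big|\,Z_t\big)=g_{t,T}(Z_t),\qquad
 g_{t,T}:=\frac12\sum_{n=1}^N\big(V_t(\lambda_n)+V_{T-t}(\lambda_n)\big)d_n .
\]
Stationarity, Jensen's inequality and a pathwise application of \eqref{eq:second} give
\[
 \frac1T\int_0^T\|g_{t,T}\|_p^p\dd t\le\frac1T\,\widetilde\E\|\mathcal KF\|_{L^p(\R;X)}^p\le C^p\|f\|_p^p .
\]
Substitute $t=\theta T$ and let $T\to\infty$. By \eqref{eq:Vt} and Fatou's lemma,
\[
 \Big\|\sum_{n=1}^NA(\lambda_n+A)^{-1}d_n\Big\|_p\le C\|f\|_p .
\]

\smallskip
\emph{Step 2: The angle.}
This is the argument of \cite{CP}. Let $\xi_1,\dots,\xi_N\in\R\setminus\{0\}$ and $x_1,\dots,x_N\in\Dom(A)$, and let $\zeta_1,\dots,\zeta_N$ be independent and uniformly distributed on the unit circle. For $F(s):=\1_{(0,T)}(s)\sum_n\zeta_ne^{i\xi_ns}x_n$ and $0<t<T$,
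\[
 \mathcal KF(t)=\frac12\sum_{n=1}^N\zeta_ne^{i\xi_nt}\big(V_t(i\xi_n)+V_{T-t}(-i\xi_n)\big)x_n .
\]
The factors $e^{i\xi_nt}$ do not change the joint distribution of the $\zeta_n$. Passing to the limit as in Step 1, we obtain
\[
 \Big\|\sum_{n=1}^N\zeta_n\me(\xi_n)x_n\Big\|_p\le C\Big\|\sum_{n=1}^N\zeta_nx_n\Big\|_p .
\]
Hence $\{A^2(\lambda+A^2)^{-1}:\lambda>0\}$ is $R$-bounded, and $\omega_R(A^2)<\pi$ by \ref{R1}. Since $A=(A^2)^{1/2}$, it follows from \ref{R3} that $\omega_R(A)<\frac\pi2$.
\end{proof}

\subsection{A functional calculus for martingale multipliers}\label{ss:calculus}
The next lemma replaces one auxiliary function of $A$ by an arbitrary one, at the cost of multiplying at least two unconditional sums. We will use it twice.

\begin{lemma}\label{lem:product}
Let $\omega_R(A)<\sigma<\pi$, and let $\eta\in H^1(\Sigma_\sigma)\cap H^\infty(\Sigma_\sigma)$ be positive on $(0,\infty)$. Let $J\ge2$ and $\mu_1,\dots,\mu_N>0$. For $1\le j\le J$ and $1\le k\le N$, let $D^j_k$ be a bounded operator on $L^p(\Omega;X)$ that commutes with the pointwise action of $\calL(X)$, where $\Omega$ is any probability space. Suppose that
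\begin{equation}\label{eq:uncond}
 \Big\|\sum_{k=1}^N\epsilon_k\,\eta(tA/\mu_k)D_k^j\Big\|\le K
\end{equation}
for all $j$, all $t>0$ and all $\epsilon\in\{-1,1\}^N$. Then
\[
 \Big\|\sum_{k=1}^N\psi(A/\mu_k)D_k^1\cdots D_k^J\Big\|\le CK^J\|\psi\|_{H^1},\qquad\psi\in H^1(\Sigma_\sigma),
\]
where $C$ depends only on $A$, $p$, $\sigma$, $\eta$ and $J$.
\end{lemma}

\begin{proof}
The integral $c:=\int_0^\infty\eta(tz)^{J+1}\frac{{\rm d}t}{t}$ is independent of $z\in\Sigma_\sigma$, and it is positive. Put $\psi_t(z):=\psi(z)\eta(tz)$. Fubini's theorem in the Dunford integral gives
\begin{equation}\label{eq:Calderon}
 \psi(A/\mu)=\frac1c\int_0^\infty\eta(tA/\mu)^J\,\psi_t(A/\mu)\frac{\dd t}{t},\qquad\mu>0 .
\end{equation}
Fix $\omega_R(A)<\nu<\sigma$. By \ref{R2}, the set $\{\psi_t(A/\mu):\mu>0\}$ has $R$-bound at most
\[
 r(t):=C'\int_{\partial\Sigma_\nu}|\psi(z)\eta(tz)|\frac{|{\rm d}z|}{|z|},
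 \qquad\text{and}\qquad
 \int_0^\infty r(t)\frac{\dd t}t\le2C'\|\eta\|_{H^1}\|\psi\|_{H^1}.
\]

Fix $t>0$ and write $\eta_k=\eta(tA/\mu_k)$, $T_k=\psi_t(A/\mu_k)$ and $U_j(\epsilon)=\sum_k\epsilon_k\eta_kD_k^j$. Let $\varepsilon^1,\dots,\varepsilon^{J-1}$ be independent Rademacher sequences and let $\varepsilon^0=(1,\dots,1)$. With products of sequences taken coordinatewise,
\[
 \sum_k\eta_k^JT_kD_k^1\cdots D_k^Jf
 =\E_\varepsilon\Big[U_1(\varepsilon^0\varepsilon^1)\cdots U_{J-1}(\varepsilon^{J-2}\varepsilon^{J-1})\sum_k\varepsilon_k^{J-1}T_k\eta_kD_k^Jf\Big].
\]
Indeed, on expanding the right-hand side, the expectation removes all terms except those in which the $J$ summation indices agree. We estimate the operators $U_1,\dots,U_{J-1}$ by \eqref{eq:uncond} and remove the $T_k$ by $R$-boundedness, pointwise on $\Omega$. This gives
\[
 \Big\|\sum_k\eta_k^JT_kD_k^1\cdots D_k^Jf\Big\|_p
 \le K^{J-1}r(t)\big(\E_\varepsilon\|U_J(\varepsilon^{J-1})f\|_p^p\big)^{1/p}\le K^Jr(t)\|f\|_p .
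\]
Integrating with respect to ${\rm d}t/t$ and using \eqref{eq:Calderon} completes the proof.
\end{proof}

\begin{proposition}\label{prop:calculus}
Let $A$ be $\M_p$-sectorial and let $\omega_R(A)<\sigma<\pi$. Then for every $\phi\in\mathcal E(\Sigma_\sigma)$ the function $\lambda\mapsto\phi(A/\lambda)$ belongs to $\M_p$.
\end{proposition}

\begin{proof}
For $\phi=\1$ this is trivial, and for $\phi=\rho$ it is the hypothesis; let $K$ be the corresponding constant. It remains to treat $\phi=\psi\in H^1(\Sigma_\sigma)$. After decreasing $\sigma$, we may assume that $\widetilde\psi(z):=z\psi'(z)$ belongs to $H^1(\Sigma_\sigma)$ as well. Fix a filtration $(\mathscr F_n)_{n=0}^N$ on a finite probability space.

\smallskip
\emph{Step 1: Lacunary blocks.}
Let $I_1,\dots,I_L$ be non-empty sets of consecutive integers in $\{1,\dots,N\}$, each lying to the left of the next. Put $D_k:=\sum_{n\in I_k}(\E_n-\E_{n-1})$, and let $\mu_k>0$ satisfy $2\mu_k\le\mu_{k+1}$. We claim that
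\begin{equation}\label{eq:blocks}
 \Big\|\sum_{k=1}^L\chi(A/\mu_k)D_k\Big\|\le CK^2\|\chi\|_{H^1},\qquad\chi\in H^1(\Sigma_\sigma),
\end{equation}
with $C$ depending only on $A$, $p$ and $\sigma$.

Given signs $\epsilon_k$, define two sequences $(\lambda_n^+)$ and $(\lambda_n^-)$ as follows. For $n\in I_k$ put
\[
 (\lambda_n^+,\lambda_n^-):=
 \begin{cases}(\mu_k,2\mu_k)&\text{if }\epsilon_k=1,\\ (2\mu_k,\mu_k)&\text{if }\epsilon_k=-1.\end{cases}
\]
If $n$ lies in none of the blocks, put $\lambda_n^\pm:=2\mu_k$ when $I_k$ is the last block preceding $n$, and $\lambda_n^\pm:=\mu_1$ when no block precedes $n$. Both sequences are non-decreasing. Subtracting the two associated martingale transforms, we find
\[
 \Big\|\sum_{k=1}^L\epsilon_k\eta(A/\mu_k)D_k\Big\|\le4K,\qquad
 \eta(z):=\rho(z)-\rho(z/2)=\frac{z}{(1+z)(2+z)} .
\]
The same bound holds with $\mu_k/t$ in place of $\mu_k$. Since $D_k^2=D_k$, Lemma \ref{lem:product} with $J=2$ gives \eqref{eq:blocks}.

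\smallskip
\emph{Step 2: General sequences.}
For $k\in\Z$ and $2^k\le\lambda<2^{k+1}$,
\[
 \psi(A/\lambda)=\psi(A/2^k)-\int_1^2\1_{\{2^ks\le\lambda\}}\,\widetilde\psi\big(A/(2^ks)\big)\frac{\dd s}s .
\]
Let $0<\lambda_1\le\dots\le\lambda_N$. For $s\in[1,2]$, let $D_k^s$ be the sum of the operators $\E_n-\E_{n-1}$ over all $n$ with $2^ks\le\lambda_n<2^{k+1}$. Then
\[
 \sum_{n=1}^N\psi(A/\lambda_n)(\E_n-\E_{n-1})
 =\sum_k\psi(A/2^k)D_k^1-\int_1^2\sum_k\widetilde\psi\big(A/(2^ks)\big)D_k^s\,\frac{\dd s}s .
\]
Because $(\lambda_n)$ is monotone, for each $s$ the non-zero operators $D_k^s$ are blocks as in Step 1. Applying the last identity to $\sum_nd_n$ and using \eqref{eq:blocks}, we conclude that $\lambda\mapsto\psi(A/\lambda)$ belongs to $\M_p$.
\end{proof}

\subsection{From Haar multipliers to dyadic shifts}\label{ss:shifts}
In this subsection and the next, $-A$ generates a bounded analytic semigroup and we assume only the Haar multiplier estimate \eqref{eq:Haar}.

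\begin{lemma}\label{lem:angle}
If \eqref{eq:Haar} holds, then $\omega_R(A)<\frac\pi2$.
\end{lemma}

\begin{proof}
We test \eqref{eq:Haar} on Rademacher series and recall that it suffices to check $R$-boundedness on distinct operators \cite[Section 8.1]{HNVW2}. It follows that $\{m(2^n\xi):n\ge1\}$ has $R$-bound at most $K$ for every $\xi\ne0$. Replacing $\xi$ by $2^{-j}\xi$, we see that the same is true of $\{m(2^n\xi):n\in\Z\}$. For $2^n\le\lambda<2^{n+1}$, \eqref{eq:ODE} gives
\[
 m(\pm\lambda)=m(\pm2^n)+\int_1^2\1_{\{2^ns\le\lambda\}}\,(m^2-m)(\pm2^ns)\frac{\dd s}s .
\]
By Minkowski's inequality and the contraction principle, each of the two sets $\{m(\pm\lambda):\lambda>0\}$ has $R$-bound at most $K+(K^2+K)\log2$. Now apply \ref{R4}.
\end{proof}

Let $b\ge2$ be an integer and let $B=(B_{ij})_{i,j=0}^{b-1}$ be a scalar matrix. For $k\ge1$, let $B^{(k)}$ be the operator on $L^p(0,1;X)$ with kernel
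\[
 b^k\sum_I\sum_{i,j=0}^{b-1}B_{ij}\1_{I_i}(t)\1_{I_j}(s).
\]
Here $I$ runs through the $b$-adic intervals of length $b^{1-k}$, and $I_0,\dots,I_{b-1}$ are the children of $I$ from left to right. Thus $B^{(k)}$ applies $B$ in the $k$-th digit and averages over all later digits. In particular, the map $B\mapsto B^{(k)}$ is linear and multiplicative.

\begin{lemma}\label{lem:shifts}
Suppose that \eqref{eq:Haar} holds and let $\omega_R(A)<\sigma<\frac\pi2$. Let $B$ be an $8\times8$ matrix all of whose row sums and column sums vanish, and let $\psi\in H^1(\Sigma_\sigma)$. Then
\[
 \sup_{N\ge1}\,\sup_{L>0}\,\Big\|\sum_{k=1}^N\psi(8^{-k}LA)B^{(k)}\Big\|_{\calL(L^p(0,1;X))}<\infty .
\]
\end{lemma}

\begin{proof}
Call $r\in\{-1,1\}^8$ \emph{balanced} if its entries sum to zero, and let $\Pi_r$ be the orthogonal projection of $\C^8$ onto the span of $r$. Suppose that $r$ and $r'$ are balanced and orthogonal. Then their coordinatewise product $rr'$ is balanced and orthogonal to both, and each of the four level sets of the pair $(r,r')$ has two elements.

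\smallskip
\emph{Step 1: Revealing the digits in a different order.}
Fix orthogonal balanced vectors $r,r'$ and signs $\epsilon_1,\dots,\epsilon_N$. Let $\omega_1,\omega_2,\dots$ be the octal digits of a point of $[0,1)$. We define a filtration with $3N$ steps, in which $\omega_k$ is revealed during the steps $3k-2$, $3k-1$ and $3k$. If $\epsilon_k=1$ we reveal first $r(\omega_k)$, then $r'(\omega_k)$, and then $\omega_k$ itself. If $\epsilon_k=-1$ we interchange $r$ and $r'$.

At each step every atom splits into two halves of equal measure. Hence some permutation of the intervals of length $8^{-N}$ carries this filtration to the dyadic one, and \eqref{eq:Haar} holds for its martingale differences. Averaging over $\pm\xi$, we may replace $m$ by $\me$ in this estimate.

If $\epsilon_k=1$, the martingale difference operators at the steps $3k-2$ and $3k-1$ are $\Pi_r^{(k)}$ and $(\Pi_{r'}+\Pi_{rr'})^{(k)}$. If $\epsilon_k=-1$, they are $\Pi_{r'}^{(k)}$ and $(\Pi_r+\Pi_{rr'})^{(k)}$. The one at step $3k$ does not depend on the signs. Subtracting the transforms that belong to $\epsilon$ and to $-\epsilon$, we obtain for all $\xi>0$
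\[
 \Big\|\sum_{k=1}^N\epsilon_k\big(\me(2^{3k-2}\xi)-\me(2^{3k-1}\xi)\big)(\Pi_r-\Pi_{r'})^{(k)}\Big\|\le2K .
\]
With $t=4/\xi$, this says that
\begin{equation}\label{eq:recode}
 \Big\|\sum_{k=1}^N\epsilon_k\,\eta(8^{-k}tA)(\Pi_r-\Pi_{r'})^{(k)}\Big\|\le2K,\qquad
 \eta(z):=\frac{z^2}{1+z^2}-\frac{z^2}{4+z^2},
\end{equation}
for all $t>0$. The function $\eta$ belongs to $H^1(\Sigma_\sigma)\cap H^\infty(\Sigma_\sigma)$ and is positive on $(0,\infty)$.

\smallskip
\emph{Step 2: Generating all cancellative matrices.}
Let $\mathcal A$ be the linear span of all products of at least two matrices of the form $\Pi_r-\Pi_{r'}$, with $r,r'$ balanced and orthogonal. This is an algebra. By \eqref{eq:recode} and Lemma \ref{lem:product} with $\mu_k=8^k/L$, the conclusion of the present lemma holds for every $B\in\mathcal A$.

Every balanced $r$ is orthogonal to some balanced $r'$, so that
\[
 \Pi_r=(\Pi_r-\Pi_{r'})(\Pi_r-\Pi_{rr'})\in\mathcal A .
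\]
Any two balanced vectors $r$ and $\tilde r$ are joined by a chain $r=r_0,r_1,\dots,r_l=\tilde r$ in which consecutive vectors differ by a transposition of two unequal entries. Consecutive vectors then have inner product $4$, so $\Pi_{r_0}\cdots\Pi_{r_l}$ is a non-zero multiple of $r\tilde r^{\top}$. Thus $r\tilde r^{\top}\in\mathcal A$. The balanced vectors span the space of vectors with sum zero, and therefore $\mathcal A$ contains every matrix with vanishing row and column sums.
\end{proof}

\subsection{Averaging over grids}\label{ss:averaging}
Let $\Lambda(t):=(1-|t|)_+$. To a $b\times b$ matrix $B$ we associate the kernel
\[
 \kappa_B(t):=\frac1b\sum_{i,j=0}^{b-1}B_{ij}\,\Lambda(t-i+j).
\]
If the entries of $B$ sum to zero, then $|\widehat\kappa_B(u)|\lesssim\min\{|u|,|u|^{-2}\}$.

\begin{lemma}\label{lem:averaging}
Let $B$ be a $b\times b$ matrix whose entries sum to zero, and let $\Phi:(0,\infty)\to\calL(X)$ be bounded and continuous. Suppose that
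\[
 \Big\|\sum_{k=1}^N\Phi(b^{-k}L)B^{(k)}\Big\|_{\calL(L^p(0,1;X))}\le C,\qquad N\ge1,\ L>0 .
\]
Then the function $a(\xi):=\int_0^\infty\Phi(\ell)\widehat\kappa_B(\ell\xi)\frac{{\rm d}\ell}{\ell}$ satisfies $\|a\|_{\FM_p}\le C\log b$.
\end{lemma}

\begin{proof}
For $y\in\R$ and $L>0$, identify each of the intervals $y+L[h,h+1)$, $h\in\Z$, with $[0,1)$. Letting the operator in the hypothesis act on each of them, we obtain an operator of norm at most $C$ on $L^p(\R;X)$. With $\ell=b^{-k}L$, the factor $B^{(k)}$ acquires the kernel
\[
 \frac1\ell\sum_{h\in\Z}\sum_{i,j}B_{ij}\,\1_{[0,\ell)}\big(t-y-(bh+i)\ell\big)\,\1_{[0,\ell)}\big(s-y-(bh+j)\ell\big).
\]
This is $b\ell$-periodic in $y$, and $L$ is a multiple of $b\ell$. Its average over $y\in[0,L)$ is therefore
\[
 \frac1{b\ell^2}\sum_{i,j}B_{ij}\big(\ell-|t-s-(i-j)\ell|\big)_+=\frac1\ell\,\kappa_B\Big(\frac{t-s}\ell\Big).
\]
It follows that $\xi\mapsto\sum_{k=1}^N\Phi(b^{-k}L)\widehat\kappa_B(b^{-k}L\xi)$ has $\FM_p$-norm at most $C$. Take $N=2n$ and integrate over $L\in[b^n,b^{n+1})$ with respect to ${\rm d}L/L$. This gives
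\[
 \Big\|\xi\mapsto\int_{b^{-n}}^{b^n}\Phi(\ell)\widehat\kappa_B(\ell\xi)\frac{\dd\ell}\ell\Big\|_{\FM_p}\le C\log b .
\]
As $n\to\infty$, these functions converge boundedly and pointwise to $a$.
\end{proof}

\begin{proposition}\label{prop:sufficiency}
If \eqref{eq:Haar} holds, then $\|m\|_{\FM_p}<\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:angle} we may fix $\omega_R(A)<\sigma<\frac\pi2$. We treat the two parts of $m=\mo+\me$ separately.

\smallskip
\emph{Step 1: The odd part.}
Let $B$ be the $8\times8$ matrix with
\[
 B_{10}=B_{21}=B_{02}=1,\qquad B_{01}=B_{12}=B_{20}=-1,
\]
and all other entries zero. Its row and column sums vanish, and
\[
 8\kappa_B(t)=2\Lambda(t-1)-\Lambda(t-2)-2\Lambda(t+1)+\Lambda(t+2).
\]
This function is odd, and for $t>0$ it equals
\[
 \sum_{j=1}^3c_j(j-t)_+,\qquad(c_1,c_2,c_3)=(-5,4,-1).
\]
Dilations are isometries of $H^1(\Sigma_\sigma)$, and $16>5+9$. By a Neumann series, there is therefore a function $\psi\in H^1(\Sigma_\sigma)$ such that
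\[
 \sum_{j=1}^3c_jj^2\psi(z/j)=-5\psi(z)+16\psi(z/2)-9\psi(z/3)=4z^3e^{-z}.
\]
For $z>0$ and $t>0$, the substitutions $s=j\ell$ give
\begin{align*}
 \int_0^\infty\psi(\ell z)\,\frac1\ell\kappa_B\Big(\frac t\ell\Big)\frac{\dd\ell}\ell
 &=\frac18\sum_{j=1}^3c_j\int_0^\infty\psi(\ell z)(j\ell-t)_+\frac{\dd\ell}{\ell^3}\\
 &=\frac18\int_0^\infty\sum_{j=1}^3c_jj^2\psi(sz/j)\,(s-t)_+\frac{\dd s}{s^3}\\
 &=\frac12\int_t^\infty z^3e^{-sz}(s-t)\dd s=\frac12ze^{-tz}.
\end{align*}
As a function of $t\in\R$, the left-hand side is odd, and the integral converges absolutely in $L^1(\R)$. It thus equals $\frac12\sgn(t)ze^{-|t|z}$. Taking Fourier transforms, we obtain
\[
 \int_0^\infty\psi(\ell z)\widehat\kappa_B(\ell\xi)\frac{\dd\ell}\ell=\frac{-i\xi z}{\xi^2+z^2},\qquad\xi\ne0 .
\]
By analytic continuation this holds for all $z\in\Sigma_\sigma$. Fubini's theorem in the Dunford integral now yields
\[
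 \mo(\xi)=\int_0^\infty\psi(\ell A)\widehat\kappa_B(\ell\xi)\frac{\dd\ell}\ell .
\]
Lemmas \ref{lem:shifts} and \ref{lem:averaging} show that $\|\mo\|_{\FM_p}<\infty$.

\smallskip
\emph{Step 2: The even part.}
Now let $b=2$ and $B=\frac12\big(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\big)$. Then $B^{(n)}=E_n-E_{n-1}$ and
\[
 w(u):=\widehat\kappa_B(u)=\frac{4\sin^4(u/2)}{u^2}.
\]
By \eqref{eq:Haar} with $\xi=\pm1/L$, Lemma \ref{lem:averaging} applies to $\Phi(\ell)=\me(1/\ell)$. Since $\me$ and $w$ are even, we find that
\[
 a(\xi):=\int_0^\infty\me(\xi/u)\,w(u)\frac{\dd u}u
 \qquad\text{satisfies}\qquad\|a\|_{\FM_p}\le K\log2 .
\]
By the second identity in \eqref{eq:ODE},
\[
 \me(\xi)-\me(\xi/u)=2\int_{1/u}^1\mo(v\xi)^2\frac{\dd v}v ,
\]
and the right-hand side has $\FM_p$-norm at most $2|\log u|\,\|\mo\|_{\FM_p}^2$. Integrating against $w(u)\,{\rm d}u/u$, we arrive at
\[
 \|\me\|_{\FM_p}\int_0^\infty w(u)\frac{\dd u}u\le K\log2+2\|\mo\|_{\FM_p}^2\int_0^\infty|\log u|\,w(u)\frac{\dd u}u .
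\]
Both scalar integrals are finite and the first one is positive. Hence $\|\me\|_{\FM_p}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\ref{it:MR} $\Rightarrow$ \ref{it:second}: After a translation, the maximal regularity estimate bounds the operator $f\mapsto\int_{-\infty}^tAS(t-s)f(s)\dd s$ on compactly supported functions in $L^p(\R;\Dom(A))$. The operator $\mathcal K$ is the mean of this operator and its reflection.

\smallskip
\ref{it:second} $\Rightarrow$ \ref{it:Msect}: This is Proposition \ref{prop:transference}.

\smallskip
\ref{it:Msect} $\Rightarrow$ \ref{it:semigroup} and \ref{it:Msect} $\Rightarrow$ \ref{it:Haar}: For $\omega_R(A)<\sigma<\frac\pi2$, the functions $e^{-z}$, $ze^{-z}$ and $z/(z\pm i)$ belong to $\mathcal E(\Sigma_\sigma)$. Apply Proposition \ref{prop:calculus}.

\smallskip
\ref{it:semigroup} $\Rightarrow$ \ref{it:Msect}: Lemma \ref{lem:basic}(3) and \ref{R4} give $\omega_R(A)<\frac\pi2$. The $\M_p$-sectoriality follows from Lemma \ref{lem:basic}(2), Minkowski's inequality and the formula
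\[
 A(\lambda+A)^{-1}x=x-\int_0^\infty e^{-s}S(s/\lambda)x\dd s .
\]

\smallskip
\ref{it:Haar} $\Rightarrow$ \ref{it:MR}: Combine Proposition \ref{prop:sufficiency} and Lemma \ref{lem:mult}.
\end{proof}

\section{Consequences}\label{sec:cons}

Ordered martingale multipliers can be multiplied, reparametrised and inserted into the functional calculus. We first use this to prove permanence properties of maximal regularity, and then turn to diagonal operators. As before, $X$ is an arbitrary Banach space and $p\in[1,\infty)$.

\subsection{Fractional powers and products of semigroups}
The first result shows that $\M_p$-sectoriality and the number $\omega_R(A)$ together govern the maximal regularity of rotated fractional powers of $A$.

\begin{corollary}\label{cor:powers}
For an $R$-sectorial operator $A$ the following assertions are equivalent:
\begin{enumerate}[label={\rm(\arabic*)}, leftmargin=*]
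\item $A$ is $\M_p$-sectorial;
\item $e^{i\theta}A^\alpha$ has maximal $L^p$-regularity for all $\alpha>0$ and $\theta\in\R$ such that $\alpha\,\omega_R(A)+|\theta|<\frac\pi2$;
\item $A^\alpha$ has maximal $L^p$-regularity for some $\alpha\in(0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) $\Rightarrow$ (2): The operator $B=e^{i\theta}A^\alpha$ is sectorial of angle less than $\frac\pi2$. Choose $\sigma\in(\omega_R(A),\pi)$ with $\alpha\sigma+|\theta|<\frac\pi2$. Then
\[
 \phi_\pm(z):=\frac{e^{i\theta}z^\alpha}{\pm i+e^{i\theta}z^\alpha}\in\mathcal E(\Sigma_\sigma),
 \qquad B(\pm i\lambda+B)^{-1}=\phi_\pm(A/\lambda^{1/\alpha}).
\]
By Proposition \ref{prop:calculus} and Lemma \ref{lem:basic}(2), $B$ satisfies assertion \ref{it:Haar} of Theorem \ref{thm:main}.

\smallskip
(2) $\Rightarrow$ (3): Take $\alpha=\frac12$ and $\theta=0$.

\smallskip
(3) $\Rightarrow$ (1): By Theorem \ref{thm:main}, $A^\alpha$ is $\M_p$-sectorial. By \ref{R3} there is a $\sigma$ with $\omega_R(A^\alpha)<\sigma<\alpha\pi$. The function $\phi(z)=\rho(z^{1/\alpha})$ belongs to $\mathcal E(\Sigma_\sigma)$, and $A(\lambda+A)^{-1}=\phi(A^\alpha/\lambda^\alpha)$. Apply Proposition \ref{prop:calculus} to $A^\alpha$, and then Lemma \ref{lem:basic}(2).
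\end{proof}

\begin{corollary}\label{cor:sums}
Let $-A_1$ and $-A_2$ generate commuting bounded analytic semigroups $S_1$ and $S_2$, and let $-A$ be the generator of $S(t)=S_1(t)S_2(t)$. If $A_1$ and $A_2$ have maximal $L^p$-regularity, then so does $A$.
\end{corollary}

\begin{proof}
We have
\[
 tAS(t)=\big(tA_1S_1(t)\big)S_2(t)+S_1(t)\big(tA_2S_2(t)\big).
\]
In particular $S$ is bounded analytic. Since $\M_p$ is an algebra, assertion \ref{it:semigroup} of Theorem \ref{thm:main} passes from $S_1$ and $S_2$ to $S$.
\end{proof}

\subsection{Schauder multipliers}
Let $(P_k)_{k\ge1}$ be the coordinate projections of a Schauder decomposition of $X$, not necessarily unconditional, and let
\[
 Ax:=\sum_{k\ge1}2^kP_kx
\]
on its natural domain. This operator is sectorial of angle $0$, and $\phi(A)P_k=\phi(2^k)P_k$ for $\phi\in\mathcal E(\Sigma_\sigma)$; see \cite[Section 10.2]{HNVW2}.

\begin{corollary}\label{cor:Schauder}
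The operator $A$ has maximal $L^p$-regularity if and only if there is a constant $C$ such that
\begin{equation}\label{eq:adapted}
 \Big\|\sum_{k=1}^NP_k\,\E(f|\mathscr F_k)\Big\|_p\le C\|f\|_p
\end{equation}
for all filtrations $(\mathscr F_k)_{k=1}^N$ on finite probability spaces and all $X$-valued $f$.
\end{corollary}

\begin{proof}
Put $Q(\lambda):=\sum_{2^k>\lambda}P_k$. These projections are uniformly bounded. For a martingale difference sequence $(d_n)_{n=1}^N$ with sum $f$ and $0<\lambda_1\le\dots\le\lambda_N$,
\[
 \sum_{n=1}^NQ(\lambda_n)d_n=\sum_{k\ge1}P_k\,\E_{n(k)}f,\qquad n(k):=\#\{n:\lambda_n<2^k\},
\]
and $n(k)$ is non-decreasing in $k$. Hence \eqref{eq:adapted} implies that $Q\in\M_p$. For the reverse implication, take $\mathscr F_0$ trivial and $\lambda_n=2^{n-1}$, apply the projection $\sum_{k\le N}P_k$ to this identity, and add the contribution of the mean of $f$. It thus suffices to show that maximal $L^p$-regularity is equivalent to $Q\in\M_p$.

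Suppose that $Q\in\M_p$ and let $\phi(z)=z/(z\pm i)$. Then $\phi'\in L^1(\R_+)$ and
\[
 \phi(A/\lambda)x=\int_0^\infty\phi'(s)Q(s\lambda)x\dd s,
\]
as one checks on the range of each $P_k$. Therefore assertion \ref{it:Haar} of Theorem \ref{thm:main} holds.

Conversely, suppose that $A$ has maximal $L^p$-regularity. The function
\[
 \beta(z):=\Big(\frac{\sin(\pi\log_2z)}{\pi\log_2z}\Big)^2
\]
belongs to $H^1(\Sigma_{\pi/2})$, and $\beta(2^j)=\1_{\{j=0\}}$ for $j\in\Z$. Since the coefficients below are absolutely summable,
\[
 \phi(z):=\rho(z)+\sum_{j\in\Z}\big(\1_{\{j>0\}}-\rho(2^j)\big)\beta(2^{-j}z)
\]
belongs to $\mathcal E(\Sigma_{\pi/2})$. It satisfies $\phi(2^j)=\1_{\{j>0\}}$, so that $Q(\lambda)=\phi(A/2^{\lfloor\log_2\lambda\rfloor})$. Theorem \ref{thm:main}, Proposition \ref{prop:calculus} and Lemma \ref{lem:basic}(2) now give $Q\in\M_p$.
\end{proof}

\begin{remark}
Corollary \ref{cor:Schauder} explains the counterexample of \cite[Proposition 3.4]{LNVW}. Let $X=\ell^1(\ell^r)$ with $r>1$, and let $P_k$ select the $k$-th coordinate of $\ell^r$. Let $\Omega=\{-1,1\}^N$ with the uniform measure and the coordinate filtration. Index $2^N$ of the coordinates of $\ell^1$ by $\Omega$, and put $f(\omega)=\delta_\omega\otimes(e_1+\dots+e_N)$. Then $\|f\|_p=N^{1/r}$. For each $1\le k<N$ there are $2^{N-k-1}$ points $\omega'$ that agree with $\omega$ in exactly the first $k$ consecutive places, and $P_k\E(f|\mathscr F_k)(\omega)$ has the entry $2^{k-N}$ at each of them. Hence the left-hand side of \eqref{eq:adapted} is at least $(N-1)/2$, and maximal regularity fails.

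For the canonical decomposition of $\Rad^p(Y)$, inequality \eqref{eq:adapted} is Stein's inequality in the Banach space $Y$, which is studied in \cite{vN}. For deterministic maximal regularity, Stein's inequality thus has the role that condition $(S_p)$ has for stochastic maximal regularity in \cite[Theorem 4.12]{LNVW}.
\end{remark}

\section*{AI disclosure statement}
This paper, including its proofs, was written by an AI system.

\end{document}
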